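\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem*{theorema}{Theorem A}
\newtheorem*{theoremb}{Theorem B}
\newtheorem{lemma}{Lemma}[section]
\def\C{\mathbb{C}}
\def\V{\mathcal{V}}
\def\W{\mathcal{W}}
\def\re{\operatorname{Re}}
\def\im{\operatorname{Im}}
\def\diag{\operatorname{diag}}
\def\db{\overline{\partial}}
\def\by{\mathbf{y}}
\def\bu{\mathbf{u}}
\def\bv{\mathbf{v}}
\def\bw{\mathbf{w}}
\def\bp{\boldsymbol{\varphi}}
\def\bc{\boldsymbol{\chi}}
\begin{document}
\title{Radially distributed values and differential equations}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The known entire functions with zeros on one ray and $1$-points on two other rays come from solutions of Baxter's functional equation. We show that every non-degenerate solution of this equation whose zeros obey the Bohr--Sommerfeld rule is the spectral determinant of a unique Schr\"odinger operator of the type conjectured by Bazhanov, Lukyanov and Zamolodchikov. We also determine the entire solutions of finite order of Sibuya's equation whose zeros accumulate in one direction only. Up to scaling, only one transcendental entire function has positive zeros and all its $1$-points on the rays $\arg z=\pm2\pi/5$.
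\end{abstract}

\section{Introduction and results}
The zeros of an entire function may be placed at will, but its zeros and $1$-points together are subject to strong restrictions. This is visible already when both are required to lie on rays from the origin. The following result is due to Biernacki~\cite{Bi} and Milloux~\cite{Mi} for finite order, a hypothesis removed by a theorem of Edrei~\cite{Ed}.

\begin{theorema}
An entire function whose zeros lie on one ray and whose $1$-points lie on another ray is a polynomial.
\end{theorema}

Bergweiler and Eremenko~\cite{BE1} proved a normal family version of Theorem~A, and they treated further configurations in~\cite{BE2,BE3}. With one more ray, transcendental examples appear.

\begin{theoremb}
If $\alpha=2\pi/5$ or $0<\alpha\leq\pi/3$, then some transcendental entire function has only positive zeros and has all its $1$-points on the rays $\arg z=\pm\alpha$.
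\end{theoremb}

For $\alpha=2\pi/n$, Bergweiler, Eremenko and Hinkkanen~\cite{BEH} obtained such functions from a linear differential equation. Eremenko~\cite{E1} settled the other cases. He observed that only a functional equation is needed, and he solved it without any differential equation. One may thus ask whether differential equations are just one source of solutions, or whether they account for all of them. We show that, for solutions with the natural distribution of zeros, the differential equation can always be recovered.

Let $m>2$ and $\ell\geq-\frac12$ be real, and put
\[
\alpha=\frac{2\pi}{m+2},\quad \omega=e^{i\alpha},\quad \rho=\frac12+\frac1m,\quad \nu=\ell+\frac12 .
\]
On the Riemann surface of $\log x$ we consider the equation
\begin{equation}\label{ode}
-y''+V(x)y=\lambda y
\end{equation}
with
\begin{equation}\label{pot}
V(x)=x^m+\frac{\ell(\ell+1)}{x^2}-2\frac{d^2}{dx^2}\log P(x^{m+2}),
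\end{equation}
where $P$ is a polynomial and $P(0)\neq0$. Let $\V(m,\ell)$ be the set of those $V$ for which all solutions are meromorphic on this surface, for every $\lambda\in\C$. These are the ``monster potentials'' of~\cite{BLZ2}; we allow multiple zeros of $P$. Objects belonging to $P=1$ carry the superscript~$0$.

There are unique solutions $\varphi$ and $y$ with $\varphi(x,\lambda)\sim x^{\ell+1}$ as $x\to0$ and
\begin{equation}\label{sub}
y(x,\lambda)\sim(2i)^{-1/2}x^{-m/4}\exp\!\left(-\tfrac{2}{m+2}x^{(m+2)/2}\right)
\quad\text{as }x\to\infty,\ |\arg x|<\tfrac32\alpha .
\end{equation}
The functions $y_k(x,\lambda)=\omega^{k/2}y(\omega^{-k}x,\omega^{2k}\lambda)$ are solutions too, with Wronskians $W(y_k,y_{k+1})=1$. The \emph{Stokes multiplier} $C_V=W(y_{-1},y_1)$ and the \emph{spectral determinant} $Q_V=W(y_0,\varphi)$ are entire functions of $\lambda$ which satisfy Baxter's equation
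\begin{equation}\label{tq}
C(\lambda)Q(\lambda)=\omega^{\nu}Q(\omega^2\lambda)+\omega^{-\nu}Q(\omega^{-2}\lambda);
\end{equation}
see~\cite{DT,BLZ1,BLZ2}. This is the functional equation behind Theorem~B, where the examples have the form $f(z)=1-C(-\omega z)C(-z/\omega)$. The zeros $\lambda_1^0<\lambda_2^0<\dots$ of $Q^0$ are positive and obey the Bohr--Sommerfeld rule $(\lambda_n^0)^\rho=c\,(n+\frac\ell2-\frac14)+o(1)$, with $c=c(m)>0$.

Our main result is the following.

\begin{theorem}\label{thm1}
Let $m>2$ and $\ell\geq-\frac12$. Let $Q$ be an entire function of order less than $1$ which satisfies~\eqref{tq} with an entire function $C$. Suppose that $Q(\lambda)$ and $Q(\omega^2\lambda)$ have no common zeros, and that the zeros $\lambda_1,\lambda_2,\dots$ of $Q$, counted with multiplicity, can be numbered so that
\begin{equation}\label{bs}
\lambda_n^\rho-(\lambda_n^0)^\rho\to0 .
\end{equation}
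Then there is exactly one $V\in\V(m,\ell)$ for which $Q/Q_V$ is constant. Conversely, every $Q_V$ satisfies these hypotheses.
\end{theorem}

A common zero $\lambda_0$ would force all points $\omega^{2k}\lambda_0$ to be zeros. So for irrational $m$ the condition on common zeros just says that $Q(0)\neq0$.

Bazhanov, Lukyanov and Zamolodchikov~\cite{BLZ2} conjectured that the functions $Q_V$ give all eigenvalues of Baxter's operator in the quantum KdV model. The function-theoretic form of this conjecture is that they give all solutions of~\eqref{tq} with the appropriate asymptotics. The closest earlier work is by Conti and Masoero~\cite{CM1,CM2}. For large $\ell$ they classified the solutions having only positive zeros and compared them with the potentials~\eqref{pot}. In Theorem~\ref{thm1} the number $\ell$ need not be large and the zeros need not be real. We make no claim about the operators of the quantum model, or about the number of potentials for which $P$ has a given degree.

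For $\alpha=2\pi/5$, that is, $m=3$, the example in Theorem~B is $f(z)=-C^0(-z)$, where $C^0$ belongs to $V^0(x)=x^3$. Here $C^0$ has only negative zeros~\cite{DDT} and satisfies Sibuya's equation~\cite{SC}
\begin{equation}\label{sib}
C(\omega\lambda)C(\omega^{-1}\lambda)=1+C(\lambda),\quad \omega=e^{2\pi i/5}.
\end{equation}
Eremenko~\cite{E2} asked whether the entire solution of this equation is essentially unique. Some restriction is needed, since $C(\lambda g(\lambda^5))$ is again a solution for every entire $g$. We impose only that the zeros are asymptotically radial.

Let $\W$ be the set of potentials $V=x^3-2(\log P)''$, where $P(x)$ is a power of $x$ times a polynomial in $x^5$, for which all solutions of~\eqref{ode} are meromorphic in $\C$ for every $\lambda$. Each $V\in\W$ lies in $\V(3,\ell)$ for some integer $\ell\geq0$.

\begin{theorem}\label{thm2}
Let $C$ be a non-constant entire solution of~\eqref{sib} of finite order whose zeros accumulate in one direction only. Then $C(\lambda)=C_V(c\lambda)$ with unique $V\in\W$ and $c\in\C\setminus\{0\}$. Conversely, all functions $C_V(c\lambda)$ are such solutions.
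\end{theorem}

At a pole with principal part $2/(x-x_0)^2$ the solutions are meromorphic if and only if the Laurent series of $V$ has no term $x-x_0$. This shows that $P=1$, $P=x$ and $P=3x^5+4$ give elements of $\W$. So even among the solutions of order $5/6$ there is no uniqueness. It is restored if the zeros lie exactly on a ray, and then the functional equation need not even be assumed.

\begin{theorem}\label{thm3}
Let $f$ be a transcendental entire function whose zeros are positive and whose $1$-points lie on the rays $\arg z=\pm2\pi/5$. Then $f(z)=-C^0(-cz)$ for some $c>0$, where $C^0$ is the Stokes multiplier of $-y''+x^3y=\lambda y$.
\end{theorem}

To prove Theorems~\ref{thm1} and~\ref{thm2} we fix $x$ and construct $y_0(x,\cdot)$ and $y_1(x,\cdot)$ as entire functions of $\lambda$ by solving a $\db$-equation. Liouville's theorem then produces a differential equation in $x$. This is the usual scheme of inverse scattering~\cite{BC}. Recovering a differential equation from functional relations in such a way has been proposed in the physics literature~\cite{GMN,FR}. The main point here is that the $\db$-equation can be controlled as $x\to\infty$ in a sector of opening greater than $\alpha$ (Lemmas~\ref{lemK} and~\ref{lemR}). Together with a symmetry, this makes $x^2V(x)$ a rational function of $x^{m+2}$.

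\section{Lemmas}
Throughout, $\frac12<\gamma<\rho$ is fixed, $\delta>0$ is small and $\eta=\delta/(2m)$. Statements about holomorphy and growth in a sector refer to large values of the variable. We write $A\lesssim B$ for $A=O(B)$, and $A\asymp B$ if also $B=O(A)$. Note that $\rho(\pi-\alpha)=\pi/2$ and $\rho\alpha=\pi/m$.

The Cauchy transform
\[
\mathcal Ch(\lambda)=\frac1\pi\int_\C\frac{h(s)}{\lambda-s}\,dA(s)
\]
satisfies $\db\,\mathcal Ch=h$. If $0<\varepsilon<1$ and $|h(s)|\leq(1+|s|)^{-1-\varepsilon}$, with $h(s)=0$ for $|s|<r$, then
\begin{equation}\label{cau}
|\mathcal Ch(\lambda)|\lesssim(1+r+|\lambda|)^{-\varepsilon}.
\end{equation}

\begin{lemma}\label{lemC}
Let $\beta>-1$ be non-integral. Let finitely many open sectors $S_j$ cover $\C\setminus\{0\}$, and let $h_j$ be holomorphic in $S_j$, with $h_j-h_k=O(|z|^\beta)$ in $S_j\cap S_k$. Then there is an entire function $H$ with $h_j-H=O(|z|^\beta)$ in $S_j$ for all $j$.
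\end{lemma}
\begin{proof}
Combine the $h_j$, by a partition of unity in $\arg z$, to a smooth function $h$ vanishing near $0$. Then $h-h_j=O(|z|^\beta)$ and $\db h=O(|z|^{\beta-1})$. Take $H=h-z^n\mathcal C(z^{-n}\db h)$ with $n=[\beta]+1$.
\end{proof}

\begin{lemma}\label{lemO}
Let $h$ be holomorphic and $O(|\lambda|)$ for $|\arg\lambda|<\pi-\alpha+\delta$. If
\[
h(e^{i(\pi-\alpha)}\lambda)+h(e^{-i(\pi-\alpha)}\lambda)=2c_0+O(1/|\lambda|)\quad\text{for }|\arg\lambda|<\delta,
\]
then $h(\lambda)=c_1\lambda^\rho+c_0+O(|\lambda|^{-\gamma})$ for some $c_1\in\C$.
\end{lemma}
\begin{proof}
Apply Lemma~\ref{lemC} with $\beta=-\gamma/\rho$ to $h_1(z)=h(z^{1/\rho})-c_0$ and $h_2(z)=-h_1(-z)$. As $1/\rho<2$, the function $H$ has degree at most $1$, and $H(z)+H(-z)\to0$. Thus $H(z)=c_1z$.
\end{proof}

For given $C$ and $Q$ we put $C_k(\lambda)=C(\omega^{2k}\lambda)$ and $Q_k(\lambda)=\omega^{k\nu}Q(\omega^{2k}\lambda)$. Then~\eqref{tq} reads $C_0Q_0=Q_1+Q_{-1}$. For $C=C_V$ and $Q=Q_V$ we have
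\begin{equation}\label{rel}
y_{k-1}+y_{k+1}=C_ky_k,\quad \varphi=Q_0y_1-Q_1y_0 .
\end{equation}
If $x$ is not a pole, then $y$, $\varphi$ and their derivatives are entire functions of $\lambda$ of order at most $\rho$. Moreover, \eqref{sub} holds locally uniformly in $\lambda$ and may be differentiated. These facts are standard; see~\cite{Si,DDT}.

For the behavior as $\lambda\to\infty$ we put $\kappa=\sqrt{-\lambda}$ and
\[
q=x^m-\lambda,\quad \zeta=\int_0^x\sqrt q\,dx,\quad a=\int_0^\infty\!\left(\sqrt{t^m+1}-t^{m/2}\right)dt .
\]

\begin{lemma}\label{lemW}
Let $V\in\V(m,\ell)$. In {\rm(a)} and {\rm(b)}, let $\lambda\to\infty$ with $|\arg(-\lambda)|\leq\pi-\delta$.

{\rm(a)} On a ray $\arg x=\theta$ with $|\theta|\leq\eta$ which contains no pole we have, uniformly for $|x|\geq1$,
\[
y\sim(2i)^{-1/2}q^{-1/4}e^{a(-\lambda)^\rho-\zeta},\quad \varphi\sim b\kappa^{-\nu}q^{-1/4}e^{\zeta},
\]
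as well as $y'\sim-\sqrt q\,y$ and $\varphi'\sim\sqrt q\,\varphi$. Here $b=2^\nu\Gamma(\nu+1)/\sqrt{2\pi}$. Hence $Q_V\sim2b(2i)^{-1/2}\kappa^{-\nu}e^{a(-\lambda)^\rho}$.

{\rm(b)} Away from the poles we have $y\sim(2i\kappa)^{-1/2}e^{a(-\lambda)^\rho-\kappa x}$ and $y'\sim-\kappa y$, locally uniformly for $|\arg x|<\pi$, and locally uniformly in $\C$ if $V\in\W$.

{\rm(c)} $C_V(\lambda)\sim\exp\left(2a\sin(\pi/m)\lambda^\rho\right)$ for $|\arg\lambda|\leq\pi-\delta$.

{\rm(d)} For bounded $x$ and $\arg x$, all $\lambda$ and $j=0,1$,
\[
|\partial_x^j\varphi^0|\lesssim\left(\frac{|x|}{1+|\kappa x|}\right)^{\ell+1-j}e^{|\re\kappa x|}.
\]
\end{lemma}
\begin{proof}
On the ray in (a) we have $|q|\asymp|x|^m+|\lambda|$, and $\re\zeta$ increases. The integral of $|q^{-1/4}(q^{-1/4})''|+|V-x^m|\,|q|^{-1/2}$ over the part where $|x|\geq|\kappa|^{-1/2}$ tends to $0$. So the Liouville--Green approximation~\cite[Chapter~6]{Ol} applies there. On the remaining segment, the Volterra iteration starting from the Bessel solution $\Gamma(\nu+1)(2/\kappa)^\nu\sqrt x\,I_\nu(\kappa x)$ shows that $\varphi$ is asymptotic to this solution. This gives (a), and the same iteration gives (d).

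For (b), join $x$ to the ray in (a) by a segment which avoids the poles and makes an angle less than $\delta/4$ with the positive axis. Along it $\re\kappa x$ increases and $V$ is bounded, so the Liouville--Green approximation applies again.

On each ray other than $\arg\lambda=0,\pm2\alpha,\pi$, one term of $C=(Q_1+Q_{-1})/Q_0$ dominates, and (a) gives (c). The Phragm\'en--Lindel\"of principle makes (c) uniform.
\end{proof}

We shall use the sectors
\[
S=\{-2\alpha<\arg\lambda<0\},\quad S'=\{0<\arg\lambda<2\pi-2\alpha\}
\]
and $\Sigma=\{-\eta<\arg x<\alpha+\eta\}$. By (a) and (c) we have, in closed subsectors of the sectors named and with constants $c>0$,
\begin{gather}
|Q_0^0Q_1^0|\,|\lambda|^\nu\asymp1\ \text{ in }S,\qquad |Q_0^0Q_1^0|\geq e^{c|\lambda|^\rho}\ \text{ in }S',\label{QQ}\\
\frac{Q_{-1}^0}{Q_1^0}\sim e^{i(c\lambda^\rho-\pi\nu)}\quad\text{and}\quad\left|\frac{C^0}{Q_1^0Q_{-1}^0}\right|\asymp|\lambda|^\nu\quad\text{for }|\arg\lambda|<2\alpha .\label{Qt}
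\end{gather}

Let $\by_k^0$ and $\bp^0$ be the column vectors formed by $y_k^0$ and $\varphi^0$ and their $x$-derivatives. We norm $\C^2$ by
\[
\|\bv\|=p^{1/2}|v_1|+p^{-1/2}|v_2|,\quad p=(|x|^m+|\lambda|)^{1/2},
\]
so that $|\det(\bu,\bv)|\leq\|\bu\|\|\bv\|$. For fixed $x$, we call two of the above vectors $\bu^0,\bv^0$ \emph{transversal} on a ray of the $\lambda$-plane if $\|\bu^0\|\|\bv^0\|\lesssim|\det(\bu^0,\bv^0)|$ there. Put $K=\|\by_0^0\|\|\by_1^0\|$.

\begin{lemma}\label{lemK}
{\rm(i)} Let $\theta=\arg x$ satisfy $|\theta-k\alpha|<\pi$ for the indices $k$ concerned. Then $\by_0^0,\by_1^0$ are transversal in $S$, and $\by_{-1}^0,\by_1^0$ are transversal for $|\arg\lambda|<2\alpha$. The pair $\bp^0,\by_k^0$ is transversal if $\arg\lambda$ lies in $(-2k\alpha,2\pi-2k\alpha)\cap(-2\theta,2\pi-2\theta)$.

{\rm(ii)} If $\lambda$ has angular distance at least $\delta$ from $\partial S$, then
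\[
K\lesssim|Q_0^0Q_1^0|\,|\lambda|^\nu,
\]
uniformly for $x\in\Sigma$ with $|x|\geq\varepsilon$, for each $\varepsilon>0$.

If $V^0=x^3$, then {\rm(i)} holds for all $x\in\C$, and for $\lambda\in S$ the estimate {\rm(ii)} is also locally uniform in $\C$.
\end{lemma}
\begin{proof}
Let $\kappa_k=|\lambda|^{1/2}e^{i(\arg\lambda-\pi)/2}$, with $\arg\lambda$ taken in $(-2k\alpha,2\pi-2k\alpha)$. For $x$ in a compact set, Lemma~\ref{lemW} gives
\[
\|\by_k^0\|\asymp|Q_k^0|\,|\lambda|^{\nu/2}|e^{-\kappa_kx}|,\quad \|\bp^0\|\lesssim|\lambda|^{-\nu/2}e^{|\re\kappa_kx|}.
\]
We have $\kappa_1=-\kappa_0$ in $S$, $\kappa_1=\kappa_0$ in $S'$, and $\kappa_1=-\kappa_{-1}$ for $|\arg\lambda|<2\alpha$. Also $\re\kappa_kx>0$ if $-2\theta<\arg\lambda<2\pi-2\theta$. With~\eqref{QQ} and~\eqref{Qt} this proves everything except (ii) for $|x|>1$.

On the ray $\arg x=-\eta$, Lemma~\ref{lemW}(a) yields $\|\by_0^0\|\|\bp^0\|\lesssim|Q_0^0|$ and $\|\by_0^0\|\lesssim|Q_0^0||\lambda|^{\nu/2}$ for $|x|\geq1$. Since $\by_1^0=(\bp^0+Q_1^0\by_0^0)/Q_0^0$, we obtain
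\[
K\lesssim1+|Q_0^0Q_1^0||\lambda|^\nu\lesssim|Q_0^0Q_1^0||\lambda|^\nu
\]
there. The same holds for $\arg x=\alpha+\eta$, with the indices $0$ and $1$ interchanged. Now $K$ is comparable to the largest modulus of the four functions
\[
\partial_x^jy_0^0\cdot\partial_x^ky_1^0\cdot\left(x+|\lambda|^{1/m}\right)^{m(1-j-k)/2},\quad j,k\in\{0,1\}.
\]
For fixed $\lambda$ they are holomorphic and, by~\eqref{sub}, bounded in $\Sigma\cap\{|x|>1\}$. The maximum principle gives (ii).
\end{proof}

Now let entire functions of order less than $1$ be given: either a solution $C$ of~\eqref{sib}, in which case $V^0=x^3$, or a solution $C,Q$ of~\eqref{tq}. A \emph{frame} is a pair $\by_0,\by_1$ of entire $\C^2$-valued functions of $\lambda$, of order less than $1$, with $\det(\by_0,\by_1)=1$. It determines all $\by_k$, and in the second case $\bp$, by~\eqref{rel}.

In the first case we have
\begin{equation}\label{y3}
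\by_3=(C_1C_2-1)\by_1-C_2\by_0=C_{-1}\by_1-C_2\by_0,
\end{equation}
and in fact~\eqref{sib} is equivalent to the periodicity $\by_{k+5}=-\by_k$. We consider the list $\by_0,\dots,\by_4$ in the first case and the list $\bp,\by_{-1},\by_0,\by_1$ in the second. The determinant of two members of the list is $\pm1$, $\pm C_k$ or $\pm Q_k$, whatever the frame. For the rest of this section we assume that
\begin{equation}\label{ass}
C/C^0\to1\quad\text{and, in the second case,}\quad Q/Q^0\to1
\end{equation}
on all but finitely many rays.

We say that a frame is \emph{normalized at $x$} if, on every ray outside a set of directions of measure less than $\pi/2$, the list contains $\bu,\bv$ such that $\bu^0,\bv^0$ are transversal and
\begin{equation}\label{norm}
\|\bu-\bu^0\|=o(\|\bu^0\|),\quad\|\bv-\bv^0\|=o(\|\bv^0\|).
\end{equation}

\begin{lemma}\label{lemU}
Two frames normalized at the same point have the same first components.
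\end{lemma}
\begin{proof}
Consider a ray on which~\eqref{norm} holds and on which each determinant of two members of the list is asymptotic to the one for $V^0$. For any $\bw$ in the list,
\[
\det(\bu,\bv)\,\bw=\det(\bw,\bv)\,\bu+\det(\bu,\bw)\,\bv,
\]
and likewise with superscript $0$. Transversality and the inequality $|\det(\bw^0,\bv^0)|\leq\|\bw^0\|\|\bv^0\|$ show that $\|\bw-\bw^0\|=o(\|\bw^0\|)$. So~\eqref{norm} holds on this ray for every pair.

There are two opposite rays which are of this kind for both frames. The matrix $M$ taking one frame to the other is entire of order less than $1$. Computing it from a transversal pair, we see that the operator norm $\|M-I\|$ tends to $0$ on both rays. Hence its first row tends to $(1,0)$ there. By the theorems of Phragm\'en--Lindel\"of and Liouville, this row is $(1,0)$.
\end{proof}

The next lemma produces the differential equation.

\begin{lemma}\label{lemR}
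Let $X=\Sigma$, or let $X=\C$ and $V^0=x^3$. Let $d\colon\C\to\C$ be smooth, with
\begin{equation}\label{dhyp}
d=O(|\lambda|^{-\gamma})\quad\text{and}\quad K\,|\db d|=O(|\lambda|^{-1-\gamma}),
\end{equation}
locally uniformly for $x\in X$ and uniformly for $x\in\Sigma$, $|x|\geq1$. Then for $x$ outside a discrete subset $Z$ of $X$ there is a frame which for large $|\lambda|$ has the form
\begin{equation}\label{frame}
\by_0=e^dR\,\by_0^0,\quad\by_1=e^{-d}R\,\by_1^0,\quad\text{where }\|R-I\|\to0\text{ as }\lambda\to\infty .
\end{equation}
Its first components $y_0,y_1$ are meromorphic in $x$, have Wronskian $1$, and satisfy~\eqref{ode} with a function $V$ meromorphic in $X$. For each $\lambda$ we have $y_0\sim y_0^0$ as $x\to\infty$ in $\Sigma$.
\end{lemma}
\begin{proof}
Let $d_r=\psi(|\lambda|/r)d$, where $\psi$ is smooth, $0$ on $[0,1]$ and $1$ on $[2,\infty)$. Put $\Psi^0=(\by_0^0,\by_1^0)$. The matrix $\Psi=R\,\Psi^0\diag(e^{d_r},e^{-d_r})$ is entire in $\lambda$ if and only if $\db R=RA$, where
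\[
A=-\db d_r\cdot\Psi^0\diag(1,-1)(\Psi^0)^{-1}.
\]
The matrix $A$ is holomorphic in $x$ and has trace $0$. Its entries are formed from the products of $y_0^0$ or its derivative with $y_1^0$ or its derivative. Thus
\begin{equation}\label{Aest}
p|A_{12}|+|A_{11}|+|A_{22}|+p^{-1}|A_{21}|\lesssim K|\db d_r| .
\end{equation}
We solve the equation $R=I+\mathcal TR$, where $\mathcal TR=\mathcal C(RA)$, in the space of bounded continuous matrix functions. By~\eqref{dhyp} and~\eqref{Aest} we have $A=O(|\lambda|^{-1/2-\gamma})$, locally uniformly in $x$. As $\gamma>\frac12$, the operator $\mathcal T$ is compact and depends holomorphically on $x$.

Suppose first that $x\in\Sigma$ is large, depending on $r$. Then $K\leq3$ for $|\lambda|\leq2r$ by~\eqref{sub}. After conjugation by the matrix $\diag(|x|^{m/4},|x|^{-m/4})$, which does not depend on $\lambda$, we therefore have $A=O(|\lambda|^{-1/2-\gamma})$ with a constant independent of $x$ and $r$. Since $A=0$ for $|\lambda|\leq r$, \eqref{cau} shows that $\mathcal T$ has norm $O(r^{1/2-\gamma})$. For large $r$ the equation is thus solvable, and
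\begin{equation}\label{large}
|R_{11}-1|+|x|^{m/2}|R_{12}|=O(r^{1/2-\gamma}).
\end{equation}

Fix one such $r$. By the analytic Fredholm theorem~\cite{St}, $(I-\mathcal T)^{-1}$ is meromorphic in $X$. Let $Z$ be its set of poles and let $x\notin Z$. By~\eqref{cau}, the first column of $R-I$ is $O(|\lambda|^{1/2-\gamma})$. The second column of $A$ is $O(|\lambda|^{-1-\gamma})$, so the second column of $R-I$ is $O(|\lambda|^{-\gamma})$. Hence $\|R-I\|\to0$. Also $\det R$ is entire and therefore equal to $1$. So the columns of $\Psi$ form a frame satisfying~\eqref{frame}.

By Liouville's theorem, every larger $r$ gives the same $\Psi$ for large $x\in\Sigma$. For $|\lambda|\leq r$ we have $y_0=R_{11}y_0^0+R_{12}\partial_xy_0^0$. Letting first $x$ and then $r$ tend to $\infty$ in~\eqref{large}, we obtain $y_0\sim y_0^0$.

Finally, the matrix
\[
U=\Psi_x\Psi^{-1}=R_xR^{-1}+R\begin{pmatrix}0&1\\V^0-\lambda&0\end{pmatrix}R^{-1}
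\]
is entire in $\lambda$ and has trace $0$. Cauchy's estimate gives $R_x\to0$ as $\lambda\to\infty$. Hence
\[
U=\begin{pmatrix}0&1\\V^0&0\end{pmatrix}-\lambda\begin{pmatrix}R_{12}R_{22}&-R_{12}^2\\R_{22}^2&-R_{12}R_{22}\end{pmatrix}+o(1).
\]
As $R_{12}$ and $R_{22}-1$ are $O(|\lambda|^{-\gamma})$, Liouville's theorem yields $U_{12}=1$, $U_{11}=v_1(x)$ and $U_{21}=v_2(x)-\lambda$. So the first row of $\Psi$ satisfies~\eqref{ode} with $V=v_1'+v_1^2+v_2$, and its Wronskian is $\det\Psi=1$.
\end{proof}

\begin{lemma}\label{lemS}
Suppose that the frames in Lemma~\ref{lemR} are normalized. Then their first components continue meromorphically to the Riemann surface of $\log x$, with
\begin{equation}\label{sym}
y_{k-1}(x,\lambda)=\omega^{-1/2}y_k(\omega x,\omega^{-2}\lambda)
\end{equation}
and, in the second case, $\varphi(x,\lambda)=\omega^{-\ell-1}\varphi(\omega x,\omega^{-2}\lambda)$. Moreover, $V(x)=x^{-2}F(x^{m+2})$, where $F$ is meromorphic in $\C\setminus\{0\}$ and $F(z)=z+O(1)$ as $z\to\infty$.
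\end{lemma}
\begin{proof}
If the $\by_k$ form a frame normalized at $\omega x$, then the vectors
\[
\widetilde\by_{k-1}(\lambda)=\omega^{-1/2}\diag(1,\omega)\,\by_k(\omega^{-2}\lambda)
\]
also satisfy~\eqref{rel}, with $\widetilde\bp(\lambda)=\omega^{-\ell-1}\diag(1,\omega)\bp(\omega^{-2}\lambda)$. The vectors belonging to $V^0$ transform in the same way. So the new frame is normalized at $x$. (In the second case we use here that the normalization is given by pairs from $\bp,\by_0,\by_1$; this will be so in Section~\ref{s4}.) For $|\arg x|<\eta$, Lemma~\ref{lemU} now gives~\eqref{sym} and the formula for $\varphi$. These provide the continuation, and they show that $V(x)=\omega^2V(\omega x)$. Thus $V$ has the stated form.

Write $y_0(x,0)=g(x)y_0^0(x,0)$. Then $g\to1$ in $\Sigma$, and Cauchy's estimate gives
\[
V-V^0=\frac{g''}{g}+2\,\frac{g'}{g}\,\frac{\partial_xy_0^0}{y_0^0}=o(|x|^m)\quad\text{for }0\leq\arg x\leq\alpha .
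\]
Hence $F(z)-z$ is holomorphic and $o(|z|)$ near $\infty$, and thus bounded.
\end{proof}

We also recall a fact from~\cite[Proposition~3.3]{DG}. If all solutions of~\eqref{ode} are meromorphic at $x_0$ for every $\lambda$, then
\begin{equation}\label{dg}
V(x)=\frac{n(n+1)}{(x-x_0)^2}+O(1)\quad\text{with an integer }n\geq0 .
\end{equation}
Suppose that $F$ in Lemma~\ref{lemS} is holomorphic at $0$, and hence rational. Let $P$ have a zero of multiplicity $n(n+1)/2$ at $x_0^{m+2}$ for each pole $x_0\neq0$. Then $x^2\bigl(V-x^m+2(\log P(x^{m+2}))''\bigr)$ is a rational function of $x^{m+2}$ without poles on the sphere. Thus
\begin{equation}\label{form}
V(x)=x^m+\frac{F(0)}{x^2}-2\frac{d^2}{dx^2}\log P(x^{m+2}).
\end{equation}

\section{Proof of Theorem~\ref{thm2}}\label{s3}
Here $m=3$, $\rho=5/6$ and $V^0=x^3$. If $V\in\W$, then $y$ is single-valued. So $y_{k+5}=-y_k$, and $C_V$ satisfies~\eqref{sib}. By Lemma~\ref{lemW}(c), its zeros accumulate only in the negative direction. This proves the converse part.

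Now let $C$ be as in the theorem. It has infinitely many zeros: otherwise it would also take the value $-1$ only finitely often, and~\eqref{sib} has no non-constant polynomial solution. After a rotation, its zeros accumulate in the direction $\pi$ and its $(-1)$-points in the directions $\pi\pm\alpha$. By~\cite[Theorem~4]{BEH}, the order is $\pi$ divided by the largest gap between these directions, that is, $5/6$.

Thus $C$ has genus $0$, and $|C|$ grows faster than every power of $|\lambda|$ for $|\arg\lambda|\leq\frac\pi2-\delta$. Two applications of~\eqref{sib} give
\[
C(\omega^{3/2}\lambda)C(\omega^{-3/2}\lambda)=\left(1+\frac1{C(\omega^{1/2}\lambda)}\right)\left(1+\frac1{C(\omega^{-1/2}\lambda)}\right)=1+O\!\left(\frac1{|\lambda|}\right)
\]
for $|\arg\lambda|<\delta$. As $\frac32\alpha=\pi-\alpha$, Lemma~\ref{lemO} applies to $\log C$ and yields
\begin{equation}\label{Cas}
C(\lambda)=\exp\left(c_1\lambda^\rho+c_0+O(|\lambda|^{-\gamma})\right)
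\end{equation}
for $|\arg\lambda|\leq\pi-\alpha$. The product representation shows that $\log C(r)$ is unbounded and that its argument tends to $0$ as $r\to+\infty$. Hence $c_1>0$. Inserting~\eqref{Cas} in~\eqref{sib} we find that $e^{c_0}=1$. The formula
\[
C(\lambda)=\frac{1+C(\omega^{\mp1}\lambda)}{C(\omega^{\mp2}\lambda)}
\]
extends~\eqref{Cas} to $|\arg\lambda|\leq\pi-\delta$. All this applies to $C^0$ as well. After rescaling $\lambda$ we therefore have
\begin{equation}\label{w3}
w:=\log(C/C^0)=O(|\lambda|^{-\gamma})\quad\text{for }|\arg\lambda|\leq\pi-\delta .
\end{equation}

The function $\frac12\left(w(\omega^{-2}\lambda)-w(\omega^4\lambda)\right)$ is holomorphic in closed subsectors of $-\pi/5<\arg\lambda<7\pi/5$. Both bounding rays lie inside $S$. Using a cut-off in $\arg\lambda$, we obtain a smooth function $d$ which agrees with it for large $\lambda\in S'$, while for large $\lambda$ the derivative $\db d$ is $O(|\lambda|^{-1-\gamma})$ and is supported in a closed subsector of $S$. By Lemma~\ref{lemK} and~\eqref{QQ}, Lemma~\ref{lemR} applies with $X=\C$.

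The resulting frames are normalized. In $S$ we use the pair $\by_0,\by_1$. In $S'$ the choice of $d$ gives $C_{-1}e^{-d}/C_{-1}^0=C_2e^{d}/C_2^0$, and so
\[
\by_3=(1+o(1))R\,\by_3^0
\]
by~\eqref{y3} and~\eqref{frame}. Since $|\arg(\omega^4\lambda)|<2\alpha$ in $S'$, Lemma~\ref{lemK}(i) with the indices shifted by $2$ shows that $\by_1^0,\by_3^0$ are transversal there.

So Lemma~\ref{lemS} applies. Now $V$ and all solutions are meromorphic in $\C$. By~\eqref{dg} at $x_0=0$ and by~\eqref{form}, we have $V\in\W$. As $y_0\sim y_0^0$, the function $y_0$ is the solution $y$ of~\eqref{sub}. By~\eqref{sym} the $y_k$ are the solutions defined in the introduction, and $C=W(y_{-1},y_1)=C_V$.

It remains to prove uniqueness. Lemma~\ref{lemW}(c) determines $c$. Suppose that $C_V=C_{\widetilde V}$. By Lemma~\ref{lemW}(b), the solutions of the two equations give normalized frames at each $x$ which is not a pole. Lemma~\ref{lemU} shows that $y=\widetilde y$, and thus $V=\widetilde V$.

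\section{Proof of Theorem~\ref{thm1}}\label{s4}
Let $Q$ be as in the theorem. We first compare $Q$ with $Q^0$. Then we apply Lemma~\ref{lemR}, and finally we study the resulting equation as $x\to0$.

The function $u=\log(Q/Q^0)$ is holomorphic in closed subsectors of $0<\arg\lambda<2\pi$. By~\eqref{bs} we have $\lambda_n-\lambda_n^0=o(\lambda_n^0/n)$. As both functions have genus $0$, it follows that
\begin{equation}\label{up}
\lambda u'(\lambda)=\sum_{n=1}^\infty\frac{\lambda(\lambda_n-\lambda_n^0)}{(\lambda-\lambda_n)(\lambda-\lambda_n^0)}\to0
\end{equation}
in these subsectors. So $u=o(\log|\lambda|)$, and the difference of the values of $u$ at two points of equal modulus tends to $0$. As in the proof of Lemma~\ref{lemW}(c) we deduce that $C/C^0\to1$ for $|\arg\lambda|\leq\pi-\delta$. Let $w=\log(C/C^0)$, with $w\to0$.

Put $t=Q_{-1}/Q_1$. In closed subsectors of $0<\arg\lambda<2\alpha$ the functions $t$ and $t^0$ are exponentially small by~\eqref{Qt}, and~\eqref{tq} gives
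\begin{equation}\label{wu}
w(\lambda)=u(\omega^2\lambda)-u(\lambda)+\log\frac{1+t}{1+t^0}.
\end{equation}
In $S$ the same holds with $1/\omega$ and $1/t$ in place of $\omega$ and $t$. Consider
\[
\sigma(\lambda)=w(\lambda)-u(\omega^2\lambda)-u(\omega^{-2}\lambda),\quad|\arg\lambda|<2\alpha .
\]
In closed subsectors of $S$, both $\sigma(\lambda)$ and $\sigma(\omega^2\lambda)$ equal $-u(\lambda)-u(\omega^2\lambda)$ up to exponentially small terms. We may thus apply Lemma~\ref{lemC}, with $\beta=-2\alpha/\pi$, to $\sigma$ as a function of $z=\lambda^{\pi/\alpha}$. The entire function obtained is $o(\log|z|)$ and hence constant. Multiplying $Q$ by a constant, we may assume that it is $0$. Then
\begin{equation}\label{sg}
\sigma(\lambda)=O(|\lambda|^{-2})\ \text{ for }|\arg\lambda|<2\alpha,\qquad u(\lambda)+u(\omega^2\lambda)=O(|\lambda|^{-2})\ \text{ in }S,
\end{equation}
again in closed subsectors.

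By the second relation, Lemma~\ref{lemO} applies to $u(-\lambda)$ with $c_0=0$, and clearly $c_1=0$. So $u=O(|\lambda|^{-\gamma})$ for $\alpha\leq\arg\lambda\leq2\pi-\alpha$. Using~\eqref{sg} once more, we obtain
\begin{equation}\label{rate}
u=O(|\lambda|^{-\gamma})\ \text{ for }0<\arg\lambda<2\pi,\qquad w=O(|\lambda|^{-\gamma})\ \text{ for }|\arg\lambda|<2\alpha,
\end{equation}
in closed subsectors. In particular, \eqref{ass} holds.

For large $|\lambda|$ we now put
\[
2d(\lambda)=\begin{cases}
0,&-2\alpha+2\delta\leq\arg\lambda\leq-2\delta,\\
-w(\lambda),&|\arg\lambda|\leq\delta,\\
u(\lambda)-u(\omega^2\lambda),&2\delta\leq\arg\lambda\leq2\pi-2\alpha-2\delta,\\
w(\omega^2\lambda),&|\arg\lambda+2\alpha|\leq\delta .
\end{cases}
\]
In the four gaps we interpolate by a partition of unity in $\arg\lambda$, and we extend $d$ smoothly to $\C$. For large $|\lambda|$ the derivative $\db d$ vanishes outside the gaps. In a gap it is $O(1/|\lambda|)$ times the difference of the two adjacent expressions.

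In the two gaps contained in $S$ this difference is $O(|\lambda|^{-\gamma})$, and $K$ is bounded. In the gap $\delta<\arg\lambda<2\delta$, the function $K$ may be exponentially large. But there $t/t^0=1+O(|\lambda|^{-\gamma})$, so the difference is $O(|t^0||\lambda|^{-\gamma})$ by~\eqref{wu}. Lemma~\ref{lemK}(ii) and~\eqref{QQ} give
\[
K|t^0|\lesssim|Q_0^0Q_{-1}^0|\,|\lambda|^\nu\lesssim1 .
\]
The fourth gap is treated in the same way, with $Q_2^0/Q_0^0$ in place of $t^0$. Thus~\eqref{dhyp} holds, and Lemma~\ref{lemR} applies with $X=\Sigma$.

The resulting frames are normalized. In $S$ we use $\by_0,\by_1$. For $2\delta<\arg\lambda<2\pi-2\alpha-2\delta$ the choice of $d$ gives
\[
\bp=Q_0\by_1-Q_1\by_0=e^{(u(\lambda)+u(\omega^2\lambda))/2}R\,\bp^0,
\]
and $\bp^0,\by_0^0$ are transversal by Lemma~\ref{lemK}(i). So Lemma~\ref{lemS} applies. We claim that for each $\lambda$
\begin{equation}\label{claim}
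\varphi(x,\lambda)\sim x^{\ell+1}\quad\text{as }x\to0,\ |\arg x|\leq\alpha/2 .
\end{equation}
To prove this we construct a normalized frame for small $x$ in a second way.

Since $Q_0$ and $Q_1$ have no common zeros, there are entire functions $s_0,s_1$ with $s_0Q_0+s_1Q_1=1$. For any frame put $\bc=s_0\by_0+s_1\by_1$. Then $\det(\bc,\bp)=1$, and the frame can be recovered from $\bp$ and $\bc$. We have
\[
\frac{\by_k}{Q_k}=\bc+\mu_k\bp,\qquad\mu_1-\mu_{-1}=\frac{C}{Q_1Q_{-1}}=\frac1{Q_0Q_1}+\frac1{Q_0Q_{-1}},
\]
with meromorphic functions $\mu_k$ independent of the frame. Define $\bc^0$ and $\mu_k^0$ correspondingly and put $g_k=\mu_k^0-\mu_k$.

The function $g_1$ is holomorphic for $-\frac32\alpha<\arg\lambda<\pi+\delta$, and $g_{-1}$ is holomorphic in the mirror image of this sector. Near the negative axis, $g_1-g_{-1}=O(e^{-c|\lambda|^\rho})$ by~\eqref{QQ} and~\eqref{rate}. By~\eqref{Qt} and~\eqref{sg},
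\begin{equation}\label{jump}
g_1-g_{-1}=\frac{C^0}{Q_1^0Q_{-1}^0}\,(1-e^\sigma)=O(|\lambda|^{\nu-2})\quad\text{for }|\arg\lambda|<\tfrac32\alpha .
\end{equation}
Choose a non-integral $\beta\in(\nu-1,\nu-\frac12)$. Adding an entire multiple of $\bp$ to $\bc$ adds the same entire function to $g_1$ and $g_{-1}$. By Lemma~\ref{lemC} we may thus assume that $g_{\pm1}=O(|\lambda|^\beta)$.

Let $x$ be small, with $\theta=\arg x$ satisfying $|\theta|\leq\alpha/2$. We glue $g_1$ and $g_{-1}$ to a smooth function $g$, using $g_1$ above and $g_{-1}$ below the rays $\arg\lambda=\pi$ and $\arg\lambda=-2\theta$. Near the first ray we use a cut-off in $\arg\lambda$. Near the second we use a cut-off in $\im(x\sqrt\lambda)$, which varies only where $|\im(x\sqrt\lambda)|<\delta$. Finally we multiply by $\psi(|x^2\lambda|)$, with $\psi$ as in the proof of Lemma~\ref{lemR}. The vectors
\[
\bp=R\,\bp^0,\quad\bc=R\,(\bc^0+g\,\bp^0)
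\]
are entire in $\lambda$ if and only if $\db R=RA$, where now $A\bv=-\db g\cdot\det(\bv,\bp^0)\,\bp^0$.

After conjugation by $\diag(|x|^{-1/2},|x|^{1/2})$, Lemma~\ref{lemW}(d) gives
\[
|A|\lesssim|\db g|\,|\lambda|^{-\ell}|x|\,e^{2|\im x\sqrt\lambda|}\quad\text{for }|x^2\lambda|\geq1,
\]
and $A=0$ for $|x^2\lambda|\leq1$. There are three regions to consider.
\begin{itemize}
\item For $1\leq|x^2\lambda|\leq2$ we have $\db g=O(|\lambda|^{\beta-1})$, and so $A=O(|\lambda|^{-3/2})$.
\item Along the second ray, \eqref{jump} gives $\db g=O(|x||\lambda|^{\nu-5/2})$, and so $A=O(|x|^2|\lambda|^{-2})$.
\item Near the negative axis $A$ is exponentially small, since $\rho>\frac12$.
\end{itemize}
By~\eqref{cau}, the operator $R\mapsto\mathcal C(RA)$ has norm $O(|x|)$. Thus $R=I+\mathcal C(RA)$ has a solution, with $\det R=1$ and
\begin{equation}\label{small}
|R_{11}-1|+|x|^{-1}|R_{12}|=O(|x|).
\end{equation}
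For fixed $x$ we have $A=O(|\lambda|^{-2})$. Hence $R-I=O(|\lambda|^{-\gamma})$, and $\|R-I\|\to0$.

In the sector of $g_k$, where $k=\pm1$, we have
\[
\frac{\by_k}{Q_k}=R\left(\frac{\by_k^0}{Q_k^0}+(g-g_k)\bp^0\right).
\]
There $\by_0$ and $\by_1$ can be expressed through $\bp$ and $\by_k$, dividing only by $Q_k$. So they have order less than $1$ and form a frame. On rays where eventually $g=g_k$, the pair $\bp,\by_k$ satisfies~\eqref{norm}, and $\bp^0,\by_k^0$ are transversal by Lemma~\ref{lemK}(i). Thus this frame is normalized at $x$.

By Lemma~\ref{lemU}, its first components agree with the functions of Lemma~\ref{lemS}, except possibly on a discrete set of $x$. Hence $\varphi=R_{11}\varphi^0+R_{12}\partial_x\varphi^0$ there. Now~\eqref{small} shows that $\varphi$ has no poles for small $x$ and satisfies~\eqref{claim}.

By Lemma~\ref{lemS} we have $\varphi(x,0)=x^{\ell+1}\Phi(x^{m+2})$, with $\Phi$ meromorphic in $\C\setminus\{0\}$. By~\eqref{claim}, $\Phi$ is holomorphic at $0$ and $\Phi(0)=1$. Since $V=\varphi''/\varphi$ for $\lambda=0$, the function $F$ is holomorphic at $0$, with $F(0)=\ell(\ell+1)$. So $V\in\V(m,\ell)$ by~\eqref{form}. The functions $y_0$ and $\varphi$ are the solutions specified in the introduction, and $Q=W(y_0,\varphi)=Q_V$.

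To prove uniqueness, let $Q_V/Q_{\widetilde V}$ be constant. By Lemma~\ref{lemW}(a) the constant is $1$, and so also $C_V=C_{\widetilde V}$. The same lemma shows that both equations give normalized frames at the points $|x|\geq1$ of a suitable ray, by means of the pair $\bp,\by_0$. Lemma~\ref{lemU} yields $y=\widetilde y$ and hence $V=\widetilde V$.

For the converse, let $Q=Q_V$. By~\eqref{rel}, $Q_0$ and $Q_1$ have no common zeros. By Lemma~\ref{lemW}(a) and (c), the large zeros of $Q$ are the solutions of $Q_{-1}/Q_1=-1$ near the positive axis, and $Q_{-1}/Q_1$ has the asymptotics given in~\eqref{Qt}. Rouch\'e's theorem shows that $\lambda_n^\rho-(\lambda_{n+j}^0)^\rho\to0$ for some integer $j$. The computation~\eqref{up} then gives $\lambda u'(\lambda)\to-j$. As $Q/Q^0\to1$, we have $j=0$.

\section{Proof of Theorem~\ref{thm3}}
Let $\alpha=2\pi/5$ and $\rho=5/6$. By Edrei's theorem~\cite{Ed}, $f$ has finite order. It has infinitely many zeros and $1$-points, since otherwise $f$ or $1-f$ would have the form $P_1e^{P_2}$ with polynomials $P_j$, and the other value would accumulate in opposite directions. By Biernacki's theorem~\cite[Theorem~B]{BEH}, both rays carry infinitely many $1$-points. By~\cite[Theorem~4]{BEH}, the order of $f$ is $\rho$.

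Put $L(r)=\log M(r,f)$. It is shown in the proof of~\cite[Theorem~4]{BEH} that the limit functions of $\log|f(rz)|/L(r)$ as $r\to\infty$ are harmonic off the positive axis, positive for $\alpha<\arg z<2\pi-\alpha$, and zero on the boundary of this sector. This determines them. So in $L^1_{\rm loc}$ we have
\[
\frac{\log|f(rz)|}{L(r)}\to U(z):=|z|^\rho\cos\rho(\pi-\arg z),\quad0\leq\arg z\leq2\pi,
\]
and, by the same proof, $\log|f(rz)-1|/L(r)\to U^+$. Comparing the Riesz measures, we see that the zeros, and the $1$-points on each of the two rays, all have counting functions asymptotic to $L(r)/(2\pi)$. Let $E$ be the canonical product whose zeros are the moduli of the $1$-points on $\arg z=\alpha$. It follows that $\log|E(rz)|/L(r)\to U$ as well.

As in~\cite{BEH}, we multiply $f$ by its reflection. The function
\[
G(z)=\frac{f(\omega z)\overline{f(\omega\overline z)}-1}{E(z)}
\]
is entire and not identically $0$. Since $U(\omega z)+U(z/\omega)=U^+(z)$, the limit functions of $\log|G(rz)|/L(r)$ are at most $U^+-U$. This vanishes outside the sector $|\arg z|<\alpha$, whose opening is less than $\pi/\rho$. By the Phragm\'en--Lindel\"of principle the limit functions are non-positive. Thus
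\begin{equation}\label{Gs}
\log M(r,G)\leq o(L(r)).
\end{equation}

As $f$ has genus $0$, the function $f/f(0)$ is real. If $f(0)$ were not real, then $G$ would vanish, with multiplicity, at the moduli of the $1$-points on $\arg z=-\alpha$. Indeed, at these points the numerator vanishes, while $f(\omega z)=f(0)/\overline{f(0)}\neq1$ and so $E\neq0$. This contradicts~\eqref{Gs} and Jensen's formula. Hence $f$ is real.

In this section a subscript $k$ denotes the substitution $z\mapsto\omega^kz$. The quotient $(1-f)/(E_1E_{-1})$ is constant, and evaluation at a zero of $f$ shows that it is positive. After multiplying $E$ by a real constant we thus have
\[
1-f=E_1E_{-1},\quad f_1f_{-1}-1=EG,\quad G=E_2EE_{-2}-E_2-E_{-2}.
\]
Modulo $f$ this gives $E_1E_{-1}\equiv1$ and $E_{\pm1}G_{\pm1}\equiv-1$. So $G_1G_{-1}-1$ is divisible by $f$. By~\eqref{Gs} and Jensen's formula it vanishes identically. Hence $G$ has no zeros, and $G=\pm1$. Replacing $E$ by $-E$ if necessary, we may assume that $G=1$. Since $\omega^5=1$, we obtain
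\[
1=G_2=E_{-1}(E_2E-1)-E=-E_{-1}f_1-E .
\]
Thus $-E_{-1}f_1=1+E=f_1f_{-1}$, and so $f=-E$. This means that $C(\lambda)=-f(-\lambda)$ satisfies~\eqref{sib}.

The last step is a version of a known uniqueness argument for such equations; cf.~\cite{HR}. By~\eqref{w3} we may rescale $\lambda$ by a positive factor so that $C/C^0\to1$ for $|\arg\lambda|\leq\alpha$. Both $C$ and $C^0$ are real, have only negative zeros and are positive on $[0,\infty)$. So $h=\log|C/C^0|$ is bounded and harmonic in this sector, and~\eqref{sib} gives
\[
2\,|h(re^{\pm i\alpha})|=\left|\log\frac{1+C(r)}{1+C^0(r)}\right|\leq|h(r)|\quad\text{for }r\geq0 .
\]
The maximum principle yields $\sup|h|\leq\frac12\sup|h|$. Hence $h=0$ and $C=C^0$.

\begin{thebibliography}{99}
\bibitem{BLZ1} V. V. Bazhanov, S. L. Lukyanov and A. B. Zamolodchikov, Spectral determinants for Schr\"odinger equation and $Q$-operators of conformal field theory. J. Stat. Phys. 102 (2001).
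\bibitem{BLZ2} V. V. Bazhanov, S. L. Lukyanov and A. B. Zamolodchikov, Higher-level eigenvalues of $Q$-operators and Schr\"odinger equation. Adv. Theor. Math. Phys. 7 (2003).
\bibitem{BC} R. Beals and R. R. Coifman, Scattering and inverse scattering for first order systems. Comm. Pure Appl. Math. 37 (1984).
\bibitem{BE1} W. Bergweiler and A. Eremenko, Radially distributed values and normal families. arXiv:1709.05034.
\bibitem{BE2} W. Bergweiler and A. Eremenko, Radially distributed values and normal families, II. arXiv:1809.04842.
\bibitem{BE3} W. Bergweiler and A. Eremenko, Meromorphic functions with three radially distributed values. arXiv:2011.05899.
\bibitem{BEH} W. Bergweiler, A. Eremenko and A. Hinkkanen, Entire functions with two radially distributed values. Math. Proc. Cambridge Philos. Soc. 165 (2018); arXiv:1509.03283.
\bibitem{Bi} M. Biernacki, Sur la th\'eorie des fonctions enti\`eres. Bull. Acad. Polon. Sci. Lett., S\'er. A (1929).
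\bibitem{CM1} R. Conti and D. Masoero, Counting monster potentials. J. High Energy Phys. (2021), no.~2.
\bibitem{CM2} R. Conti and D. Masoero, On solutions of the Bethe Ansatz for the quantum KdV model. Comm. Math. Phys. 402 (2023).
\bibitem{DDT} P. Dorey, C. Dunning and R. Tateo, Spectral equivalences, Bethe ansatz equations, and reality properties in PT-symmetric quantum mechanics. J. Phys. A 34 (2001).
\bibitem{DT} P. Dorey and R. Tateo, On the relation between Stokes multipliers and the $T$-$Q$ systems of conformal field theory. Nuclear Phys. B 563 (1999).
\bibitem{DG} J. J. Duistermaat and F. A. Gr\"unbaum, Differential equations in the spectral parameter. Comm. Math. Phys. 103 (1986).
\bibitem{Ed} A. Edrei, Meromorphic functions with three radially distributed values. Trans. Amer. Math. Soc. 78 (1955).
\bibitem{E1} A. Eremenko, Entire functions, PT-symmetry and Voros's quantization scheme. arXiv:1510.02504.
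\bibitem{E2} A. Eremenko, Entire functions with radially distributed zeros and $1$-points, and some functional equations. Problem note, 2017, \texttt{www.math.purdue.edu/\~{}eremenko/dvi/radial.pdf}.
\bibitem{FR} D. Fioravanti and M. Rossi, On the origin of the correspondence between classical and quantum integrable theories. Phys. Lett. B 838 (2023).
\bibitem{GMN} D. Gaiotto, G. W. Moore and A. Neitzke, Wall-crossing, Hitchin systems, and the WKB approximation. Adv. Math. 234 (2013).
\bibitem{HR} L. Hilfiker and I. Runkel, Existence and uniqueness of solutions to $Y$-systems and TBA equations. Ann. Henri Poincar\'e 21 (2020).
\bibitem{Mi} H. Milloux, Sur la distribution des valeurs des fonctions enti\`eres d'ordre fini, \`a z\'eros r\'eels. Bull. Sci. Math. 51 (1927).
\bibitem{Ol} F. W. J. Olver, Asymptotics and special functions. Academic Press, New York, 1974.
\bibitem{Si} Y. Sibuya, Global theory of a second order linear ordinary differential equation with a polynomial coefficient. North-Holland, Amsterdam, 1975.
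\bibitem{SC} Y. Sibuya and R. H. Cameron, An entire solution of the functional equation $f(\lambda)+f(\omega\lambda)f(\omega^{-1}\lambda)=1$. Lecture Notes in Math. 312, Springer, Berlin, 1973.
\bibitem{St} S. Steinberg, Meromorphic families of compact operators. Arch. Rational Mech. Anal. 31 (1968).
\end{thebibliography}
\end{document}
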